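\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\tht}{\theta}
\newcommand{\dl}{\delta}
\newcommand{\Lm}{\Lambda}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[universality of central configurations]{Universality of central configurations and the problem of spin in the planar $n$-body problem}
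\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Along a total collision or completely parabolic solution of the $n$-body problem, the normalized configuration is now known to converge to a central configuration. How it converges depends on the singularity of the potential at the limit. We prove that in the planar Newtonian problem this singularity can be arbitrary. Up to adding a nondegenerate quadratic form, every analytic germ with finite Milnor number occurs at a central configuration with nearly equal positive masses, and varying the masses unfolds it versally. Consequently, for every $k$, there are collision and parabolic solutions that converge exactly at the rate $|\log t|^{-1/k}$. We also construct solutions that remain as close as we like to their limiting shape and still spin any prescribed number of times.
\end{abstract}

\maketitle

\section{Introduction}

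We identify the plane with $\cc$. Bodies with masses $m_a>0$ and positions $q_a\in\cc$, $a=1,\dots,n$, move according to
\begin{equation}\label{eq;n-body}
 m_a\ddot q_a=\nabla_aU(q),\qquad U(q)=\sum_{a<b}\frac{m_am_b}{|q_a-q_b|}.
\end{equation}
Let $\|q\|^2=\sum_a m_a|q_a|^2$ be the mass norm. If the center of mass is at the origin, we call $\hat q=q/\|q\|$ the normalized configuration, and its class modulo rotations the shape.

\begin{definition}
Let $q(t)$ be a solution with center of mass at the origin. It is a \emph{total collision} solution if it is defined for small $t>0$ and $q(t)\to0$ as $t\to0$. It is \emph{completely parabolic} if all mutual distances lie between two positive multiples of $t^{2/3}$ for large $t$.
\end{definition}

We place the collision in the past, which is no restriction since time can be reversed. In both cases $\hat q(t)$ approaches the set of central configurations.

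\begin{definition}
A \emph{central configuration}, or CC, is a positive multiple of a critical point of
\begin{equation}\label{eq;F}
 F_m(q)=U(q)+\tfrac12\|q\|^2 .
\end{equation}
Its \emph{nullity} is the dimension of the kernel of the Hessian of $F_m$, regarded as a function on $(\cc^n\setminus\{0\})/SO(2)$. The CC is \emph{degenerate} if the nullity is positive, and \emph{isolated} if it is an isolated critical point on this quotient.
\end{definition}

The function $F_m$ has a nondegenerate minimum with respect to the center of mass and the size. Eliminating these three variables leaves $\frac32U(\hat q)^{2/3}$. Hence the notions above agree with the usual ones for $U$ on the space of shapes.

The problem of infinite spin asks whether $\hat q(t)$ can rotate forever without converging. Moeckel and Montgomery \cite{MM25} excluded this for planar total collisions whose limiting shape is isolated. Under the same assumption, partial collisions were treated in \cite{GSZ25,WY25}, parabolic solutions by Wang and Yu \cite{WY25}, and total collisions in higher dimensions in \cite{PZ26,YZ26}. Recently the assumption was removed. We state the case that we need.

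\begin{theorem}[Wang and Yu \cite{WY26}]\label{thm;WY}
For every total collision solution and every completely parabolic solution, $\hat q(t)$ converges to a CC.
\end{theorem}

The whole difficulty of the problem lies at degenerate CCs. At a nondegenerate one, $\hat q(t)$ converges like a power of $t$. Chazy \cite{Chazy18} postulated that every CC is nondegenerate, and Palmore \cite{Pa76} showed that this is false. Further degenerate CCs and their bifurcations have been studied in explicit families, see for instance \cite{MS88,LS06,SXY25,ZX26}. X.~Yu \cite{Yu19} analyzed the spin problem for small nullity. The general proofs use the \L ojasiewicz inequality, which applies to every analytic function, and they give no information about which singularities actually occur. The same issue lies behind Smale's sixth problem \cite{Sm98}, which is equivalent to the statement that every planar CC is isolated. That statement is known for $n\le4$ \cite{HM06} and for $n=5$ \cite{AK12,CT26,LL26,To26}. This leads to the following question.

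\emph{How degenerate can a CC with positive masses be, and how badly can a collision or parabolic solution converge?}

Our main result is that Newton's law imposes no restriction at any finite order.

\begin{theorem}\label{thm;univ}
Let $p\ge1$, $k\ge2$ and $\ep>0$. There exist $n$, positive masses $m^0$ with $\max_a m^0_a<(1+\ep)\min_a m^0_a$, and a critical point $q^0$ of $F_{m^0}$ with the following property. Near $q^0$, the quotient by rotations has analytic coordinates $(u,v)\in\rr^p\times\rr^{2n-1-p}$, depending analytically on $m$ near $m^0$ and centered at $q^0$ when $m=m^0$, in which
\[
 F_m=g_m(u)+\sum_i\pm v_i^2 .
\]
Moreover, the map
\[
 m\longmapsto\big(\partial^\gamma g_m(0)\big)_{1\le|\gamma|\le k}
\]
vanishes at $m^0$ and is a submersion there.
\end{theorem}

Thus $q^0$ has nullity $p$, the reduced function is flat to order $k$, and every small $k$-jet is obtained by changing the masses. Recall that the Milnor number of an analytic germ $f$ is the dimension of $\rr\{u\}/(\partial_1f,\dots,\partial_pf)$.

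\begin{cor}\label{cor;sing}
Let $f:(\rr^p,0)\to(\rr,0)$ be an analytic germ with $df(0)=0$ and finite Milnor number. There are positive masses, with ratios as close to $1$ as we like, and an isolated planar CC near which, in suitable analytic coordinates on the quotient,
\[
 F_m=\mathrm{const}+f(u)+\sum_i\pm v_i^2 .
\]
Varying the masses gives a versal unfolding of $f$, up to additive constants.
\end{cor}

In particular, every bifurcation of critical points of finite codimension occurs among planar CCs, and the center manifolds used in \cite{MM25,WY25} can have any dimension. As far as we know, even the existence of CCs with arbitrarily large Milnor number is new. The statement is in the spirit of the universality theorem for planar linkages \cite{KM02}. Here, however, every pair of bodies interacts, and only the masses can be chosen.

The next two theorems show that Theorem \ref{thm;WY} has no quantitative version that is uniform in $n$.

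\begin{theorem}\label{thm;slow}
For every integer $k\ge1$ there are positive masses and a completely parabolic solution such that $\hat q(t)$ converges to an isolated CC $\hat q_*$, and
\[
 |\log t|^{1/k}\,\|\hat q(t)-\hat q_*\|
\]
has a finite positive limit as $t\to\infty$. The same statement holds for total collision solutions as $t\to0$.
\end{theorem}

\begin{theorem}\label{thm;spin}
Let $M>0$ and $0<\ep<1$. There are positive masses and a solution $q(t)$, $0<t<\infty$, with zero angular momentum, which is both a total collision solution and completely parabolic, and which has the following properties.
\begin{enumerate}
\item[(a)] It is nearly homothetic: for all $t$ and all $a$,
\[
 \Big|\dot q_a-\frac{2}{3t}q_a\Big|\le\frac{\ep}{t}|q_a|,\qquad
 \Big|\ddot q_a+\frac{2}{9t^2}q_a\Big|\le\frac{\ep}{t^2}|q_a| .
\]
\item[(b)] If $\hat q_*=\lim_{t\to\infty}\hat q(t)$, there is a continuous function $\vartheta$ with
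\[
 \|\hat q(t)-e^{\ii\vartheta(t)}\hat q_*\|\le\ep\quad\text{for all } t,
 \qquad \sup\vartheta-\inf\vartheta>2\pi M .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
We do not construct a continuum of CCs, and Smale's problem remains open. The number of bodies in Theorem \ref{thm;univ} is very large and depends on $k$. What the theorem does show is that isolation cannot be proved for all $n$ by examining Taylor expansions of a bounded order.
\end{remark}

The proof uses a fixed number of concentric regular $N$-gons, with $N$ large, and rests on three observations.

First, the attraction of a ring on itself exceeds its attraction on the other rings by a factor of order $\log N$. Each ring is therefore stiff, except that it can turn, and the dependence of $F_m$ on the angles of the rings is exponentially small in $N$.

Second, modulating the masses of two rings with the same harmonic $l$ couples their angles through a term $\cos(l(\tht_i-\tht_j)+\mathrm{const})$. This is the delicate point. At leading order the bodies slide along the ring and cancel the modulation, and the coupling survives only because the ring is discrete. It is of order $(\log N)^{-4}$, and we compute its leading coefficient.

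Third, sums of functions of the differences $\tht_i-\tht_j$ produce every jet, once auxiliary angles are eliminated.

Fourier analysis of a ring goes back to Maxwell \cite{Mx59}, and it is used for CCs in \cite{MS88}. CCs made of nested polygons appear in \cite{MS95}. Garrido and Mart\'in \cite{GM26} have used the masses of a polygon as a large supply of parameters, to obtain universal dynamics in a family of celestial mechanics models. The passage from a degenerate critical point to slowly converging solutions is familiar in geometric analysis \cite{AS88}.

Sections \ref{sec;rings} and \ref{sec;red} contain the construction. Theorem \ref{thm;univ} and Corollary \ref{cor;sing} are proved in Section \ref{sec;univ}, Theorem \ref{thm;slow} in Section \ref{sec;slow}, and Theorem \ref{thm;spin} in Section \ref{sec;spin}.

\section{Concentric rings and their Hessian}\label{sec;rings}

Fix $P\ge1$ and distinct radii $R_0,\dots,R_P>0$. Let $N$ be a large odd integer and $n=(P+1)N$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $N\to\infty$. The positive constants $C,c$ may change from line to line. They depend on the data fixed before $N$, but not on $N$. The supremum, Euclidean and mass norms will differ by factors at most $N^C$, so an estimate containing such a factor holds in each of them.

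Label the bodies by $(j,a)$ with $0\le j\le P$ and $a\in\zz/N\zz$, and put $t_a=2\pi a/N$. We write
\begin{equation}\label{eq;coord}
 q_{j,a}=R_j\exp\big(\rho_{j,a}+\ii(\tht_j+t_a+\al_{j,a})\big),\qquad
 m_{j,a}=\mu_je^{x_{j,a}},
\end{equation}
with $\sum_a\al_{j,a}=0$ for each $j$. The numbers $\mu_j>0$ are chosen below. With $y=(\rho,\al)$, the variables $(\tht,y)$ are local coordinates on $\cc^n$, and a rotation adds the same constant to all $\tht_j$. We write $F(\tht,y,x)$ for the function \eqref{eq;F}.

Put $w=x-\rho/2$. Dropping the index $j$ from the variables, the potential of ring $j$ alone is
\begin{equation}\label{eq;self}
 \frac{\mu_j^2}{R_j}\sum_{a<b}e^{w_a+w_b}
 \big(2\cosh(\rho_a-\rho_b)-2\cos(t_a-t_b+\al_a-\al_b)\big)^{-1/2}.
\end{equation}
For $i\ne j$ expand
\[
 \big|R_ie^{\rho+\ii\phi}-R_je^{\rho'}\big|^{-1}=\sum_{l\in\zz}K^l_{ij}(\rho,\rho')e^{\ii l\phi}.
\]
For real $\rho,\rho'$ the coefficients are real, and they are even in $l$. Since $R_i\ne R_j$, the left side extends holomorphically to a fixed complex neighborhood of $\{\rho=\rho'=0,\ \phi\in\rr\}$. Hence $|K^l_{ij}|\le Ce^{-c|l|}$ for small complex $\rho,\rho'$. The potential between rings $i$ and $j$ is
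\begin{equation}\label{eq;mutual}
 \mu_i\mu_j\sum_{a,b}e^{x_{i,a}+x_{j,b}}\sum_{l}K^l_{ij}(\rho_{i,a},\rho_{j,b})\,
 e^{\ii l(\tht_i-\tht_j+t_a-t_b+\al_{i,a}-\al_{j,b})}.
\end{equation}

Let
\[
 \kappa(t)=\frac1{2\sin(t/2)}\quad(0<t<2\pi),\qquad
 \Lm=\sum_{a=1}^{N-1}\kappa(t_a)=\frac N\pi\log N+O(N),\qquad \dl=\frac N\Lm .
\]
Thus $\dl\sim\pi/\log N$. Define
\[
 \Phi_j(\rho)=\tfrac12R_j^2e^{2\rho}+N\sum_{i\ne j}\mu_iK^0_{ji}(\rho,0).
\]
We choose the $\mu_j$ so that
\begin{equation}\label{eq;mu}
 \frac{\Lm\mu_j}{2R_j}=\Phi_j'(0),\qquad 0\le j\le P.
\end{equation}
This is a linear system for the numbers $\Lm\mu_j$, whose off-diagonal coefficients are $O(\dl)$. For large $N$ it has a unique solution, and
\begin{equation}\label{eq;mu-asym}
 \Lm\mu_j=2R_j^3+O(\dl).
\end{equation}

Let $\bar F$ be obtained from $F$ by keeping only the terms $|l|<N/2$ in \eqref{eq;mutual}. Both functions are holomorphic on the complex domain
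\[
 \mathcal D=\{|\im\tht_j|\le N^{-1},\ |y|_\infty\le N^{-2},\ |x|_\infty\le N^{-2}\},
\]
because there the last bracket in \eqref{eq;self} equals $4\sin^2\frac{t_a-t_b}2\,(1+O(1/N))$. On $\mathcal D$ we have
\begin{equation}\label{eq;trunc}
 |F|\le N^C,\qquad |F-\bar F|\le e^{-cN}.
\end{equation}

The $l$-th Fourier coefficient of a sequence $(f_a)$ is $N^{-1}\sum_af_ae^{-\ii lt_a}$. We need four sums, each taken over $t=t_1,\dots,t_{N-1}$:
\begin{align*}
 A_l&=\sum\kappa^3(1-\cos lt), & B_l&=\sum\kappa\,(1+\cos lt),\\
 D_l&=-\sum\kappa'\sin lt, & E_l&=\sum\kappa''(1-\cos lt).
\end{align*}

\begin{lemma}\label{lem;taylor}
The Taylor polynomial of degree two of $\bar F$ in $(y,x)$ at $0$ is $T(x)+Q_\tht(y,x)$. Here $T$ is affine and independent of $\tht$, and $Q_\tht=\sum_{|l|<N/2}Q^l_\tht$, where for real arguments
\begin{equation}\label{eq;Q}
\begin{aligned}
 Q^l_\tht={}&\sum_j\frac{N\mu_j^2}{2R_j}\Big[B_l|w_j|^2+2D_l\re(\ii w_j\bar\al_j)+E_l|\al_j|^2-A_l|\rho_j|^2\\
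 &\hspace{22mm}+\Lm\big(\re(x_j\bar\rho_j)+d_j|\rho_j|^2+d'_j|x_j|^2\big)\Big]\\
 &+N^2\sum_{i<j}\mu_i\mu_j\re\big(e^{\ii l(\tht_i-\tht_j)}\,\bar\xi_i^{\,T}M^l_{ij}\,\xi_j\big).
\end{aligned}
\end{equation}
In this formula $x_j,\rho_j,\al_j,w_j$ denote the $l$-th Fourier coefficients on ring $j$, the constants $d_j,d'_j$ satisfy $d_j=1+O(\dl)$, and
\[
 \xi_j=\begin{pmatrix}x_j-\ii l\al_j\\ \rho_j\end{pmatrix},\qquad
 M^l_{ij}=\begin{pmatrix}K^l_{ij}&\partial_{\rho'}K^l_{ij}\\
 \partial_\rho K^l_{ij}&\partial_\rho\partial_{\rho'}K^l_{ij}\end{pmatrix}(0,0).
\]
\end{lemma}

\begin{proof}
Consider the terms of the truncated sum \eqref{eq;mutual} that contain no variable $(y,x)$ of one of the two rings. Summing over that ring kills all $l\ne0$. Together with $\frac12\|q\|^2$, the remaining terms give, up to a constant, the expansion of $\sum_{j,a}\mu_je^{x_{j,a}}\Phi_j(\rho_{j,a})$. By \eqref{eq;mu} and Parseval's identity, its quadratic part is the second line of \eqref{eq;Q}, with
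\[
 d_j=\frac{\Phi''_j(0)}{2\Phi'_j(0)},\qquad d'_j=\frac{\Phi_j(0)}{2\Phi_j'(0)}.
\]
The terms of \eqref{eq;mutual} that are linear in each of the two rings give the third line.

In \eqref{eq;self} the terms linear in $\al$ cancel, since $\sum_a\kappa'(t_a)=0$. The coefficient of $\rho_a$ is $-\mu_j^2\Lm/(2R_j)$, and it cancels $\mu_j\Phi_j'(0)$ by \eqref{eq;mu}. The quadratic part of \eqref{eq;self} is $\mu_j^2/R_j$ times
\[
 \sum_{a<b}\Big[\frac\kappa2(w_a+w_b)^2+\kappa'(w_a+w_b)(\al_a-\al_b)
 +\frac{\kappa''}2(\al_a-\al_b)^2-\frac{\kappa^3}2(\rho_a-\rho_b)^2\Big],
\]
where $\kappa$ and its derivatives are evaluated at $t_a-t_b$ modulo $2\pi$. In Fourier coefficients this is the first line of \eqref{eq;Q}.
\end{proof}

Let $S_\tht$ multiply the $l$-th Fourier coefficients on ring $j$ by $e^{-\ii l\tht_j}$, for $|l|<N/2$. Then
\begin{equation}\label{eq;conj}
 Q_\tht(y,x)=Q_0(S_\tht y,S_\tht x).
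\end{equation}
The map $S_\tht$ is orthogonal for real $\tht$. It and its inverse are uniformly bounded for $|\im\tht_j|\le1/N$.

\begin{lemma}\label{lem;sums}
For each fixed $l\ge1$,
\[
 (A_l,B_l,D_l,E_l)=\big(\tfrac12l^2,\,2,\,l,\,l^2\big)\Lm+O(N),
\]
\begin{equation}\label{eq;fine}
 lD_l-E_l=-\frac{l^2N}{2\pi}+O(1),\qquad \Lm+\frac{D_l}l-B_l=\frac N\pi+O(1).
\end{equation}
Moreover, if $N$ is large, then $A_l\ge\frac74\Lm$ and $E_l\ge3\Lm$ for all $2\le l<N/2$.
\end{lemma}

\begin{proof}
Each summand differs from the stated multiple of $\kappa$ by a function that is bounded on $(0,2\pi)$. This gives the first assertion.

The functions $h_1=\kappa'(1-\cos lt)$ and $h_2=\kappa\sin lt$ extend smoothly to $[0,2\pi]$, with
\[
 h_1(2\pi)-h_1(0)=l^2,\qquad h_2(2\pi)-h_2(0)=-2l .
\]
The left sides of \eqref{eq;fine} are $-\sum h_1'(t_a)$ and $-l^{-1}\sum h_2'(t_a)$. Comparing these Riemann sums with their integrals proves \eqref{eq;fine}.

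For $l=2,3,4$ the bound on $A_l$ follows from the first assertion. For $0<t\le\pi/l$ we have $\kappa\ge1/t$ and $1-\cos lt\ge2l^2t^2/\pi^2$. Using both ends of the interval $(0,2\pi)$, we get
\[
 A_l\ge\frac{2l^2N}{\pi^3}\sum_{1\le a\le N/(2l)}\frac1a .
\]
This is at least $25\pi^{-3}N\log N$ for $5\le l\le\sqrt N/2$, and at least $N^2/(2\pi^3)$ for $\sqrt N/2<l<N/2$. Both bounds exceed $\frac74\Lm$ for large $N$, as $25/\pi^2>7/4$. Finally, $\kappa''=2\kappa^3-\kappa/4$ gives $E_l\ge2A_l-\Lm/2$.
\end{proof}

Fix $l\ge1$. We use $\xi_j=(\nu_j,\rho_j)^T$, where $\nu_j=x_j-\ii l\al_j$, as variables in place of $(\al_j,\rho_j)$. Substitute $\ii l\al_j=x_j-\nu_j$ and $w_j=x_j-\rho_j/2$ in \eqref{eq;Q}. Up to a multiple of $|x_j|^2$, the square bracket becomes
\begin{align*}
 &\frac{E_l}{l^2}|\nu_j|^2-\frac{D_l}l\re(\nu_j\bar\rho_j)+\Big(\frac{B_l}4-A_l+\Lm d_j\Big)|\rho_j|^2\\
 &\qquad+2\,\frac{lD_l-E_l}{l^2}\re(x_j\bar\nu_j)+\Big(\Lm+\frac{D_l}l-B_l\Big)\re(x_j\bar\rho_j).
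\end{align*}
By \eqref{eq;mu-asym},
\begin{equation}\label{eq;units}
 \frac{N\mu_j^2\Lm}{2R_j}=2\dl\,(R_j^5+O(\dl)),\qquad
 N^2\mu_i\mu_j=4\dl^2\,(R_i^3R_j^3+O(\dl)).
\end{equation}
Therefore Lemma \ref{lem;sums} gives, up to multiples of the $|x_j|^2$,
\begin{equation}\label{eq;mode}
 \dl^{-1}Q^l_0=\bar\xi^{\,T}\mathbf H\,\xi+2\re\sum_j x_j\,\bar\xi_j^{\,T}s_j .
\end{equation}
Here $\mathbf H$ is a real symmetric matrix, the $s_j$ are real vectors, and for $i<j$
\begin{equation}\label{eq;blocks}
\begin{gathered}
 \mathbf H_{jj}=2R_j^5H_l+O(\dl),\qquad
 \mathbf H_{ij}=2\dl R_i^3R_j^3M^l_{ij}+O(\dl^2),\\
 s_j=\frac{\dl R_j^5}\pi\begin{pmatrix}-1\\1\end{pmatrix}+o(\dl),\qquad
 H_l=\begin{pmatrix}1&-\frac12\\-\frac12&\frac{3-l^2}2\end{pmatrix}.
\end{gathered}
\end{equation}
We have $\det H_l=(5-2l^2)/4\ne0$, and
\begin{equation}\label{eq;response}
 H_l^{-1}\begin{pmatrix}-1\\1\end{pmatrix}=\frac1{\frac52-l^2}\begin{pmatrix}l^2-2\\1\end{pmatrix}.
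\end{equation}

\begin{lemma}\label{lem;inverse}
For large $N$ and $|\im\tht_j|\le1/N$, the Hessian $\partial_y^2Q_\tht$ is invertible, and its inverse has norm at most $N^C$.
\end{lemma}

\begin{proof}
By \eqref{eq;conj} we may take $\tht=0$. We put $x=0$ and treat each mode separately. Since $K^l_{ij}$ decays exponentially in $l$, the last line of \eqref{eq;Q} is $O(\dl^2)\sum_j(|\rho_j|^2+|\al_j|^2)$, uniformly in $l$.

For $l=0$ we have $\al_j=0$, $B_0=2\Lm$ and $A_0=0$. So the form is $\dl\sum_j3R_j^5|\rho_j|^2+O(\dl^2)|\rho|^2$. For $l=\pm1$ we use \eqref{eq;blocks} and $\det H_1\ne0$.

For $2\le|l|<N/2$, Lemma \ref{lem;sums} and $B_l\le2\Lm$ give
\[
 \tfrac14B_l-A_l+\Lm d_j\le\big(-\tfrac14+O(\dl)\big)\Lm,\qquad E_l\ge3\Lm .
\]
Hence $Q^l_0\le-c\dl|\rho|^2$ on $\{\al=0\}$, and $Q^l_0\ge c\dl|\al|^2$ on $\{\rho=0\}$. A Hermitian matrix with these two properties has an inverse of norm at most $(c\dl)^{-1}$. To see this, pair the image of $(\rho,\al)$ with $(-\rho,\al)$ and take the real part.
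\end{proof}

For $l\ge2$ define
\[
 \Gamma^l_{ij}=(l^2-2+\partial_\rho)(l^2-2+\partial_{\rho'})K^l_{ij}(0,0).
\]

\begin{lemma}\label{lem;coupling}
Fix $l\ge2$. The critical value of $Q^l_\tht+Q^{-l}_\tht$ with respect to $y$ is
\[
 \sum_jc^l_{jj}|x_j|^2+\sum_{i<j}c^l_{ij}\re\big(e^{\ii l(\tht_i-\tht_j)}\bar x_ix_j\big),
\]
with real coefficients independent of $\tht$ and $x$. For $i<j$,
\[
 \lim_{N\to\infty}\dl^{-4}c^l_{ij}=\frac{2R_i^3R_j^3}{\pi^2(l^2-\frac52)^2}\,\Gamma^l_{ij}.
\]
The number $\Gamma^l_{ij}$ is nonzero for an open dense set of pairs $(R_i,R_j)$.
\end{lemma}

\begin{proof}
By \eqref{eq;conj} we may take $\tht=0$, and for real arguments $Q_0^{-l}=Q_0^l$. The critical value of \eqref{eq;mode} is
\[
 -\sum_{i,j}\bar x_ix_j\,s_i^T(\mathbf H^{-1})_{ij}\,s_j .
\]
The Neumann series and \eqref{eq;blocks} give, for $i<j$,
\[
 (\mathbf H^{-1})_{ij}=-\frac{\dl}{2R_i^2R_j^2}\,H_l^{-1}M^l_{ij}H_l^{-1}+O(\dl^2).
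\]
The limit now follows from \eqref{eq;response}.

For the last assertion we may assume $R_i>R_j$. On this region $\Gamma^l_{ij}$ is analytic in $(R_i,R_j)$. The binomial series shows that the leading term of $K^l_{ij}$, as $R_j/R_i\to0$, is a positive multiple of $(R_je^{\rho'})^l(R_ie^\rho)^{-l-1}$. So the leading term of $\Gamma^l_{ij}$ is a positive multiple of
\[
 (l^2-l-3)(l^2+l-2)\,R_j^lR_i^{-l-1},
\]
which is nonzero for every integer $l\ge2$.
\end{proof}

\section{Reduction to the angles of the rings}\label{sec;red}

For $0\le i<j\le P$, fix pairwise disjoint finite sets $L_{ij}$ of integers $l\ge2$. Some of them may be empty. We call the radii \emph{admissible} if they are distinct and $\Gamma^l_{ij}\ne0$ whenever $l\in L_{ij}$. By Lemma \ref{lem;coupling}, admissible radii are dense. Fix such a choice.

Let $z=(z_l)$ be a family of complex numbers indexed by $\bigcup L_{ij}$. We regard $z$ as a point of a real vector space and let it range over a fixed ball. Put
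\begin{equation}\label{eq;G}
 G(\tht,z)=\sum_{i<j}\ \sum_{l\in L_{ij}}\re\big(z_l\,e^{\ii l(\tht_i-\tht_j)}\big).
\end{equation}

Let $\eta=N^{-\beta}$, where $\beta$ is a large constant. The exponents $C$ below do not depend on $\beta$, although the lower bound required of $N$ does. Define a real vector $x(z)$ by its Fourier coefficients:
\begin{itemize}
\item for $l\in L_{ij}$, the $l$-th coefficient is $\eta$ on ring $i$ and $\eta z_l/c^l_{ij}$ on ring $j$;
\item the $(-l)$-th coefficients are the conjugates of these;
\item all other coefficients are zero.
\end{itemize}
Lemma \ref{lem;coupling} gives $|c^l_{ij}|\ge c\dl^4$, so $|x(z)|\le N^C\eta$. Let $m(z)$ be the corresponding positive masses \eqref{eq;coord}.

\begin{proposition}\label{prop;red}
If $\beta$ and then $N$ are large, the function $y\mapsto F(\tht,y,x(z))$ has a nondegenerate critical point $y_*(\tht,z)$, analytic in $(\tht,z)$. Its critical value has the form
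\[
 W(\tht,z)=W_0(z)+\eta^2G(\tht,z)+W_1(\tht,z).
\]
For each fixed $r$, the derivatives of order at most $r$ of $y_*$ are $O(N^{C+r}\eta)$, and those of $W_1$ are $O(N^{C+r}\eta^3)$.
\end{proposition}

\begin{proof}
We let $\tht$ range over the strip $|\im\tht_j|\le1/N$. We also let the real and imaginary parts of the $z_l$ range over a fixed complex polydisc that contains a neighborhood of the given ball. Write $F=T+Q_\tht+\mathcal R$. By \eqref{eq;trunc}, Lemma \ref{lem;taylor} and Cauchy's estimates, for $|y|_\infty,|x|_\infty\le N^{-3}$,
\begin{equation}\label{eq;rem}
 |\partial_y^s\mathcal R|\le N^C\big((|y|+|x|)^{3-s}+e^{-cN}\big),\qquad s=0,1,2 .
\end{equation}
For large $N$ we have $e^{-cN}\le\eta^3$.

Let $y_0$ be the critical point of $Q_\tht(\cdot,x(z))$. By Lemma \ref{lem;inverse}, $|y_0|\le N^C\eta$. The equation $\partial_yF=0$ reads
\[
 y=y_0-(\partial_y^2Q_\tht)^{-1}\partial_y\mathcal R(\tht,y,x(z)).
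\]
If $\beta$ is large, Lemma \ref{lem;inverse} and \eqref{eq;rem} show that the right side is a contraction of the ball of radius $\eta$ about $y_0$. Its fixed point $y_*$ is holomorphic in $(\tht,z)$ and real for real arguments. It is a nondegenerate critical point, and $y_*=y_0+O(N^C\eta^2)$. Hence
\[
 W=T(x(z))+Q_\tht(y_0,x(z))+O(N^C\eta^3).
\]
The sets $L_{ij}$ are disjoint, so each harmonic occurs in $x(z)$ on only one pair of rings. By Lemma \ref{lem;coupling}, $Q_\tht(y_0,x(z))-\eta^2G(\tht,z)$ does not depend on $\tht$. This proves the bounds for $r=0$ on the complex domain. Cauchy's estimates give the bounds on the derivatives at real points.
\end{proof}

\section{Universality of central configurations}\label{sec;univ}

\begin{proof}[Proof of Theorem \ref{thm;univ}]
For each $r$, the $r$-th powers of linear forms on $\rr^p$ span the homogeneous polynomials of degree $r$. So we can choose linear forms $\ell_1,\dots,\ell_P$ such that $\ell_j(u)=u_j$ for $j\le p$, and such that the powers $\ell_j^{\,r}$, $1\le j\le P$, $1\le r\le k$, span all polynomials of degree at most $k$ without constant term.

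Take $P+1$ rings. Let each $L_{ij}$ have $k+1$ elements, and choose admissible radii so close to $1$ that $\max R_j^3<(1+\ep/2)\min R_j^3$. We remove the rotations by setting $\tht_0=0$, and we use the coordinates
\[
 u=(\tht_1,\dots,\tht_p),\qquad \tilde v_j=\tht_j-\ell_j(u)\quad(p<j\le P).
\]

We first study the function \eqref{eq;G}. It has the form $\sum_{i<j}f_{ij}(\tht_i-\tht_j)$, and
\[
 f_{ij}^{(r)}(0)=\re\sum_{l\in L_{ij}}(\ii l)^rz_l .
\]
By the Vandermonde determinant, the derivatives of orders $1,\dots,k+1$ of all the $f_{ij}$ at $0$ can be prescribed independently. Every quadratic form in $\tht_1,\dots,\tht_P$ is a linear combination of the $(\tht_i-\tht_j)^2$, $0\le i<j\le P$. So there is a $z^0$ with
\[
 G(\tht,z^0)=\mathrm{const}+\tfrac12|\tilde v|^2+O(|\tht|^{k+2}).
\]
We take the ball of Section \ref{sec;red} to be centered at $z^0$.

For $(u,z)$ near $(0,z^0)$, let $\tilde v(u,z)$ be the critical point of $G$ with respect to $\tilde v$ near $0$. Let $h(u,z)$ be the critical value, and put
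\[
 J(z)=\big(\partial_u^\gamma h(0,z)\big)_{1\le|\gamma|\le k}.
\]
Since $\tilde v(u,z^0)=O(|u|^{k+1})$, we have $J(z^0)=0$. As $G$ is linear in $z$ and $\tilde v(u,z)$ is a critical point, the derivative of $h$ at $z^0$ in a direction $\dot z$ is
\[
 G\big(u,\tilde v(u,z^0),\dot z\big)=G(u,0,\dot z)+O(|u|^{k+1}).
\]
On $\{\tilde v=0\}$ we have $\tht_j=\ell_j(u)$. By varying only the functions $f_{0j}$, we obtain in this way every linear combination of the $\ell_j^{\,r}$, up to a constant and terms of order $k+1$. Thus $J$ is a submersion at $z^0$.

Now fix $\beta$ so large that $N^{C+k+2}\eta\to0$. By Proposition \ref{prop;red},
\[
 G_N:=\eta^{-2}(W-W_0)\longrightarrow G\quad\text{in }C^{k+2}\quad\text{as }N\to\infty .
\]
Define $h_N$ and $J_N$ from $G_N$ as above. By the implicit function theorem, $h_N\to h$ in $C^{k+1}$ on a fixed neighborhood of $(0,z^0)$. Hence $J_N\to J$ in $C^1$ near $z^0$. For large $N$, the map $J_N$ therefore has a zero $z^N$ near $z^0$ at which it is a submersion. Fix such an $N$, and put $m^0=m(z^N)$. By \eqref{eq;mu-asym} and the choice of radii, the ratios of these masses are less than $1+\ep$ if $N$ is large.

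Let $q^0$ be the configuration with $u=0$, with $\tilde v$ equal to the critical point of $G_N(0,\cdot,z^N)$, and with $y=y_*$. The Hessian of $F_{m^0}$ at $q^0$ with respect to $(y,\tilde v)$ is nondegenerate. Indeed, its $y$-block is nondegenerate, and the Schur complement of that block is $\eta^2\partial_{\tilde v}^2G_N$.

The analytic Morse lemma with parameters $(u,m)$ now replaces $(y,\tilde v)$ by coordinates $v$ in which $F_m=g_m(u)+\sum\pm v_i^2$. Here $g_m(u)$ is the critical value with respect to $(y,\tilde v)$. In particular
\[
 g_{m(z)}(u)=W_0(z)+\eta^2h_N(u,z).
\]
So the map in the theorem, composed with $z\mapsto m(z)$, is $\eta^2J_N$. It follows that this map vanishes at $m^0$ and is a submersion there. Its vanishing also shows that $q^0$ is a critical point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor;sing}]
We use three standard facts about an analytic germ $f$ with finite Milnor number $\mu$, see \cite{AGV85}.
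\begin{enumerate}
\item[(i)] Every analytic germ with the same $(\mu+1)$-jet is obtained from $f$ by an analytic change of coordinates (Tougeron's theorem).
\item[(ii)] The ideal $(\partial_1f,\dots,\partial_pf)$ contains all germs that vanish to order $\mu$.
\item[(iii)] An unfolding is versal up to additive constants if its derivatives with respect to the parameters, together with $1$, span the quotient by this ideal.
\end{enumerate}
Apply Theorem \ref{thm;univ} with $k=\mu+1$. The $k$-jet of $u\mapsto f(su)$ tends to $0$ as $s\to0$. For small $s>0$ it is therefore the $k$-jet of $g_m-g_m(0)$, for some $m$ close to $m^0$. By (i), $g_m-g_m(0)$ is equivalent to $f$. The critical point is isolated, because $\mu$ is finite. The map in Theorem \ref{thm;univ} is still a submersion at $m$, so (ii) and (iii) give versality.
\end{proof}

\section{Slowly converging collision and parabolic solutions}\label{sec;slow}

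The substitution
\begin{equation}\label{eq;selfsim}
 q(t)=(9/2)^{1/3}\,t^{2/3}X(\tau),\qquad \tau=\log t,
\end{equation}
turns \eqref{eq;n-body} into
\begin{equation}\label{eq;damped}
 X''+\tfrac13X'=\tfrac29\nabla F_m(X),
\end{equation}
where the gradient is taken in the mass metric. Suppose that a solution $X$ has center of mass zero and stays in a compact set without collisions. If this holds as $\tau\to+\infty$, then $q$ is completely parabolic. If it holds as $\tau\to-\infty$, then $q$ is a total collision solution.

\begin{proof}[Proof of Theorem \ref{thm;slow}]
Apply Theorem \ref{thm;univ} with $p=1$ and with $k+2$ in place of $k$. We obtain masses for which, on the quotient by rotations,
\[
 F_m=g(u)+\sum\pm v_i^2,\qquad g(u)=g(0)+b\,u^{k+2}+O(u^{k+3}).
\]
The coefficient $b\ne0$ can have either sign, and the origin is an isolated CC.

Give the quotient the metric for which the projection is a Riemannian submersion. Horizontal lifts of solutions of
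\begin{equation}\label{eq;quot}
 D_\tau Y'+\tfrac13Y'=\tfrac29\nabla F_m(Y)
\end{equation}
are solutions of \eqref{eq;damped}. The eigenvalues $\sigma$ of the linearization of \eqref{eq;quot} at the origin solve $\sigma^2+\sigma/3=2\chi/9$, where $\chi$ runs over the real eigenvalues of the Hessian. The only one on the imaginary axis is a simple eigenvalue $\sigma=0$.

By the center manifold theorem \cite{Ca81}, there is a locally invariant $C^2$ curve in phase space that is tangent to $(\partial_u,0)$ at the equilibrium. We parametrize it by $u$. Along it,
\[
 Y=(u,v(u)),\qquad u'=a(u),\qquad Y'=a(u)\,\partial_uY,
\]
where $v$ and $a$ vanish at $0$ together with their first derivatives. Hence $D_\tau Y'=o(|a(u)|)$ as $u\to0$. Equation \eqref{eq;quot} gives $|\nabla F_m|=O(|a(u)|)$, and so $|v(u)|=O(|a(u)|)$. Taking the inner product of \eqref{eq;quot} with $\partial_uY$, we get
\[
 \big(\tfrac13|\partial_u|^2+o(1)\big)\,a(u)=\tfrac29\,g'(u).
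\]
Thus $u'=\tilde b\,u^{k+1}(1+o(1))$, where $\tilde b$ has the sign of $b$. Take a solution with $u>0$ small. It tends to the origin as $\tau\to+\infty$ if $b<0$, and as $\tau\to-\infty$ if $b>0$. In both cases
\[
 u(\tau)\sim|k\tilde b\tau|^{-1/k}.
\]

Let $X(\tau)$ be a horizontal lift. It has finite length, so it converges to a critical point $X_*$, and
\[
 X(\tau)-X_*=u(\tau)\,(e+o(1)),
\]
where $e\ne0$ is the horizontal lift of $\partial_u$ at $X_*$. The vector $e$ lies in the kernel of the Hessian of $F_m$. The vector $X_*$ is an eigenvector with eigenvalue $3$, so $e\perp X_*$.

The center of mass of $X$ is a bounded combination of $e^{\tau/3}$ and $e^{-2\tau/3}$ on the half-line in question. It therefore decays exponentially, and subtracting it gives a solution with the same asymptotics. For this solution,
\[
 \Big\|\frac{X(\tau)}{\|X(\tau)\|}-\frac{X_*}{\|X_*\|}\Big\|\sim\frac{\|e\|}{\|X_*\|}\,|k\tilde b\tau|^{-1/k}.
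\]
By \eqref{eq;selfsim}, this proves both statements.
\end{proof}

\section{Solutions with many turns}\label{sec;spin}

We first show that \eqref{eq;damped} has entire solutions that follow the gradient flow of $G$. Keep the setting of Section \ref{sec;red}, and fix $z$. We now let $\tht$ range over all of $\rr^{P+1}$.

\begin{proposition}\label{prop;shadow}
Let $\tht^0\in\rr^{P+1}$. If $\beta$ and then $N$ are large, equation \eqref{eq;damped} with masses $m(z)$ has a solution on $\rr$ with $\tht(0)=\tht^0$ for which, uniformly in $\tau$,
\[
 |y|+|X'|+|\nabla F_m(X)|\le N^C\eta .
\]
In the time $s=\eta^2\tau/(3\dl)$, it satisfies
\begin{equation}\label{eq;pseudo}
 R_j^5\,\frac{d\tht_j}{ds}=\partial_{\tht_j}G(\tht)+o(1),
\end{equation}
uniformly in $s\in\rr$ as $N\to\infty$.
\end{proposition}

\begin{proof}
Use the coordinates $(\tht,\zeta)$, where $\zeta=S_\tht(y-y_*(\tht))$, in the region $|\zeta|\le\eta^2$. By \eqref{eq;coord} and Proposition \ref{prop;red}, the mass metric in these coordinates is $\mathfrak g_0+O(N^C\eta)$, where
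\[
 \mathfrak g_0=\sum_j\mu_jR_j^2\big(N\,d\tht_j^2+|d\zeta_j|^2\big)
\]
and $\zeta_j$ is the part of $\zeta$ belonging to ring $j$. There are no mixed terms in $\mathfrak g_0$, because $\sum_a\al_{j,a}=0$. The inverse of the metric and the Christoffel symbols are $O(N^C)$.

Put $H=\partial_y^2Q_0$. Since $\partial_\zeta F$ vanishes at $\zeta=0$, it follows from \eqref{eq;conj}, \eqref{eq;rem} and Proposition \ref{prop;red} that
\[
 \partial_\zeta F=H\zeta+O(N^C\eta|\zeta|),\qquad
 \partial_\tht F=\eta^2\partial_\tht G+O(N^C\eta^3).
\]
Consequently, in the region
\begin{equation}\label{eq;box}
 |\zeta|\le\eta^{5/2},\qquad|\zeta'|\le\eta^{5/2},\qquad|\tht'|\le\eta^{3/2},
\end{equation}
equation \eqref{eq;damped} takes the form
\begin{equation}\label{eq;split}
 \tht_j''+\tfrac13\tht_j'=\frac{2\eta^2}{9N\mu_jR_j^2}\,\partial_{\tht_j}G(\tht)+e_j,\qquad
 \zeta''+\tfrac13\zeta'-\mathcal A\zeta=\tilde e .
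\end{equation}
Here $e_j$ and $\tilde e$ are continuous functions of $(\tht,\zeta,\tht',\zeta')$ of size at most $N^C\eta^3$. The constant matrix $\mathcal A=\frac29\mathfrak g_0^{-1}H$ is symmetric with respect to $\mathfrak g_0$.

By Lemma \ref{lem;inverse}, each eigenvalue $\chi$ of $\mathcal A$ satisfies $N^{-C}\le|\chi|\le N^C$. So the roots $\sigma_1,\sigma_2$ of $\sigma^2+\sigma/3=\chi$ satisfy $N^{-C}\le|\re\sigma_i|\le|\sigma_i|\le N^C$. On the corresponding eigenspace, the operator on the left of the second equation is $(\partial_\tau-\sigma_1)(\partial_\tau-\sigma_2)$. Each factor is invertible on bounded functions, and the inverse is convolution with a kernel of $L^1$ norm $|\re\sigma_i|^{-1}$. Thus, for a bounded continuous function $\tilde e(\tau)$, the second equation has a unique bounded solution, and
\[
 |\zeta|+|\zeta'|+|\zeta''|\le N^C\sup|\tilde e| .
\]
In the same way, a bounded right side in the first equation determines a unique bounded $\tht'$.

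Let $\mathcal K$ be the set of $C^1$ curves $(\tht,\zeta)$ on $\rr$ that satisfy $\tht(0)=\tht^0$ and \eqref{eq;box}, and whose derivatives are $1$-Lipschitz. This set is convex, and it is compact in $C^1_{\rm loc}$. Given a curve in $\mathcal K$, evaluate the right sides of \eqref{eq;split} along it, and solve for bounded $\tht'$ and $\zeta$ with $\tht(0)=\tht^0$. The new curve satisfies
\[
 |\tht'|+|\tht''|\le N^C\eta^2,\qquad|\zeta|+|\zeta'|+|\zeta''|\le N^C\eta^3 .
\]
So it lies in $\mathcal K$ if $\beta$ is large. The resulting map of $\mathcal K$ is continuous, by dominated convergence. The Schauder--Tychonoff theorem gives a fixed point. This is a solution of \eqref{eq;damped} with the stated bounds.

Finally, $\tht_j'$ is the convolution of the right side of the first equation in \eqref{eq;split} with $e^{-\tau/3}\mathbf 1_{\tau>0}$. Since $|\tht'|\le\eta^{3/2}$, this gives
\[
 \tht_j'=\frac{2\eta^2}{3N\mu_jR_j^2}\,\partial_{\tht_j}G(\tht)+O(N^C\eta^3).
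\]
By \eqref{eq;mu-asym}, $N\mu_jR_j^2=2\dl(R_j^5+O(\dl))$, and \eqref{eq;pseudo} follows.
\end{proof}

The idea now is to twist a long chain of small rings. As the chain unwinds, conservation of angular momentum turns a large outer ring.

\begin{proof}[Proof of Theorem \ref{thm;spin}]
Put $\ep_1=\ep^2/16$, and choose $P$ with
\[
 \frac{\ep_1}8\log\frac P4>2\pi M+2 .
\]
Let $L_{j-1,j}=\{j+1\}$ for $1\le j\le P$, let the other sets be empty, and take $z_{j+1}=1/(j+1)$. Then
\[
 G=\sum_{j=1}^P\frac{\cos\psi_j}{j+1},\qquad \psi_j=(j+1)(\tht_j-\tht_{j-1}).
\]
Admissibility is invariant under a common scaling of the radii. So we can choose admissible radii for which the numbers $I_j=R_j^5$ satisfy
\[
 I_0=1,\qquad \frac{\ep_1}{2P}\le I_j\le\frac{\ep_1}P\quad(1\le j\le P).
\]

With the convention $\psi_0=\psi_{P+1}=0$, the limit of \eqref{eq;pseudo} is the gradient flow
\begin{equation}\label{eq;chain}
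 I_j\frac{d\tht_j}{ds}=\sin\psi_{j+1}-\sin\psi_j,\qquad 0\le j\le P .
\end{equation}
It conserves $\sum I_j\tht_j$. The box $\{|\psi_j|\le1\text{ for all }j\}$ is forward invariant. Indeed, on the face $\psi_j=1$ we have $d\tht_j/ds\le0\le d\tht_{j-1}/ds$, and the opposite face is similar. The only equilibria in the box have all $\psi_j=0$. Since $G$ increases strictly along nonconstant solutions, every solution in the box satisfies $\psi_j\to0$. Hence all $\tht_j$ converge to $\sum I_j\tht_j(0)/\sum I_j$.

Take $\tht^0_0=0$ and $\psi_1=\dots=\psi_P=1$. Then
\[
 \tht^0_j=\sum_{i=1}^j\frac1{i+1}\ge\log\frac P4\qquad\text{for }j\ge P/2 .
\]
As $\sum I_j\le2$, the common limit is at least $\frac{\ep_1}8\log\frac P4$. So the solution of \eqref{eq;chain} has $\tht_0(s_1)>2\pi M+1$ at some time $s_1$, which does not depend on $N$.

Let $X$ be the solution given by Proposition \ref{prop;shadow}. By \eqref{eq;pseudo} and Gronwall's inequality, it satisfies $\tht_0>2\pi M$ at the time $s_1$, provided that $N$ is large. Define $q(t)$ by \eqref{eq;selfsim}. Its center of mass is affine in $t$ and is $O(t^{2/3})$ both as $t\to0$ and as $t\to\infty$, so it vanishes. Its angular momentum is constant and is $O(t^{1/3})$ as $t\to0$, so it vanishes too. Since $X$ stays in a compact set without collisions, $q$ is both a total collision solution and completely parabolic.

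Property (a) follows from the bounds on $X'$ and $\nabla F_m(X)$ in Proposition \ref{prop;shadow}, since $|X_{j,a}|\ge R_j/2$.

For (b), let $Z$ be the normalized configuration in which ring $0$ is the regular polygon with $\tht_0=0$ and all other bodies are at the origin. The rings $1,\dots,P$ contribute a fraction at most $\ep_1+o(1)$ of $\|X\|^2$. Hence, for large $N$,
\[
 \|\hat q(t)-e^{\ii\tht_0}Z\|\le2\sqrt{\ep_1}=\ep/2\qquad\text{for all }t,
\]
where $\tht_0$ is evaluated at $\tau=\log t$. The limit $\hat q_*$ exists by Theorem \ref{thm;WY}, and it lies within $\ep/2$ of $e^{\ii\tht_*}Z$ for some $\tht_*$. So (b) holds with $\vartheta=\tht_0-\tht_*$.
\end{proof}

\end{document}
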